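\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\IZ{{\mathbb Z}}
\def\IR{{\mathbb R}}
\def\IP{{\mathbb P}}
\def\IE{{\mathbb E}}
\def\cE{{\cal E}}
\def\cG{{\cal G}}
\def\cH{{\cal H}}
\def\cI{{\cal I}}
\def\cL{{\cal L}}
\def\cN{{\cal N}}
\def\ve{\varepsilon}
\def\Cap{{\rm cap}}

\begin{document}

\begin{center}
{\bf ON LARGE DEVIATIONS FOR THE CAPACITY OF THE RANGE\\ AND BROWNIAN INTERLACEMENTS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We find the exact logarithmic asymptotics of the probability that the range of simple random walk on $\IZ^d$, $d\ge4$, has capacity below a given fraction of its typical value. The rate is the value of a variational problem whose constraint involves the Laplace exponent of the occupation-time measure of Brownian interlacements. We also treat capacities of smaller order, for which confinement to a ball is optimal. As an application we obtain Donsker--Varadhan asymptotics for the survival of a walk among random interlacements.
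\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The capacity of the range of a random walk measures how likely its path is to be hit by an independent walk started far away. It is a basic quantity in the study of random interlacements, see \cite{Szn10}, \cite{HPR}. Its typical behaviour is well understood: laws of large numbers and limit laws appear in \cite{JO}, \cite{Cha}, \cite{ASS18}, \cite{ASS19}, \cite{Sch}, and laws of the iterated logarithm in \cite{DO}. Less is known about the probability that it falls below a fixed fraction of its typical value. For the {\it volume} of the range, this question is answered by the ``Swiss cheese'' theorem of van den Berg, Bolthausen and den Hollander \cite{BBH}, carried over to random walks in \cite{Phe}, and volumes of smaller order go back to Donsker and Varadhan \cite{DV75}, \cite{DV79}. For the capacity, Asselah and Schapira \cite{AS} identified the speed of the deviations when $d\ge5$, with different constants in the upper and lower bounds. Exact constants have been obtained in \cite{AO}, \cite{AP} when $d=4,5$, for deviations that are small compared to the mean. To our knowledge, the existence and the value of the rate for deviations of the order of the mean have remained open in every dimension $d\ge4$.

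\medskip
The present article settles this question. The answer involves a functional that appears in Sznitman's work \cite{Szn13}: at a suitable low level, random interlacements are described on large scales by the occupation-time measure of Brownian interlacements, and the Laplace functional of this measure is explicit.

\medskip
To state the results, let $X$ be the continuous time simple random walk on $\IZ^d$, $d\ge4$, with unit jump rate, and let $X[0,t]$ be its range up to time $t$. By \cite{JO} and \cite{ASS19}, the capacity $\Cap(X[0,t])$ is typically close to
\begin{equation}\label{0.1}
m(t)=\gamma_d\,t\quad\mbox{when $d\ge5$},\qquad m(t)=\frac{\pi^2}{8}\,\frac{t}{\log t}\quad\mbox{when $d=4$},
\end{equation}
where $\gamma_d$ is a positive constant. We attach to $t$ a length and a speed:
\begin{equation}\label{0.2}
N=N_t=\big(d\,m(t)\big)^{\frac1{d-2}},\qquad s=s_t=\frac{t}{dN^2}.
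\end{equation}
Thus $s_t=d^{-\frac d{d-2}}\gamma_d^{-\frac2{d-2}}\,t^{\frac{d-4}{d-2}}$ when $d\ge5$, and $s_t=\frac1{2\pi^2}\log t$ when $d=4$. We write $D(\psi)=\frac12\int_{\IR^d}|\nabla\psi|^2dy$, and set, for $V\ge0$ integrable on $\IR^d$,
\begin{equation}\label{0.3}
\Gamma(V)=\inf\Big\{D(\psi)+\int V(1-\psi)^2dy;\ \psi\in C_c^\infty(\IR^d),\ 0\le\psi\le1\Big\}.
\end{equation}
When $V$ is bounded with compact support, the occupation-time measure $\cL_\alpha$ of Brownian interlacements at level $\alpha$ satisfies $\IE[e^{-\langle\cL_\alpha,V\rangle}]=e^{-\alpha\Gamma(V)}$, see Lemma \ref{lem1.2}. The rate function is
\begin{equation}\label{0.4}
I(b)=\inf\big\{D(\varphi);\ \varphi\in H^1(\IR^d),\ \|\varphi\|_2=1,\ \Gamma(\varphi^2)\le b\big\},\qquad 0<b\le1.
\end{equation}
It is finite, continuous, and positive on $(0,1)$, see Proposition \ref{prop2.1}. Our main result, Theorem \ref{theo4.1}, states that for all $d\ge4$ and $0<b<1$,
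\begin{equation}\label{0.5}
\lim_{t\to\infty}\ \frac1{s_t}\,\log P\big[\Cap(X[0,t])\le b\,m(t)\big]=-I(b).
\end{equation}
In particular, when $d=4$ the probability is polynomial in $t$, with exponent $-I(b)/(2\pi^2)$.

\medskip
Capacities of smaller order are the object of Theorem \ref{theo5.1}. Denote by $\kappa_d$ the Brownian capacity of the unit ball, and by $\lambda_d$ the principal Dirichlet eigenvalue of $-\frac12\Delta$ in this ball. When $r=r_t\to\infty$ and $r/N\to0$, we show that
\begin{equation}\label{0.6}
\log P\Big[\Cap(X[0,t])\le\frac{\kappa_d}{d}\,r^{d-2}\Big]\sim-\lambda_d\,\frac{t}{d\,r^2}.
\end{equation}
This is the cost of staying in a ball of radius $r$. As a consequence, if $\cI^u$ is an independent random interlacement at level $u>0$, with law $\IP$, then (see Corollary \ref{cor5.2})
\begin{equation}\label{0.7}
\log\,P\otimes\IP\big[X[0,t]\cap\cI^u=\emptyset\big]\sim-\Big(\frac{u\,\kappa_d}{2}\Big)^{\frac2d}\Big(\frac{\lambda_d\,t}{d-2}\Big)^{1-\frac2d}.
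\end{equation}
The same corollary exhibits a phase transition when $u$ is of order $s_t/m(t)$. All these results also hold in discrete time, see Remark \ref{rem5.3}.

\medskip
The role of $\Gamma$ can be understood as follows. By (\ref{0.2}), the level $u=\alpha/m(t)$ equals $d\alpha N^{2-d}$, which is the {\it constant intensity regime} of \cite{Szn13}. The probability that $\cI^u$ avoids the range is $\exp\{-\alpha\,\Cap(X[0,t])/m(t)\}$. Suppose that the walk spreads its time on scale $N$ with density $\varphi^2$, at a cost $e^{-sD(\varphi)}$. The range is then a thin set, which acts on the trajectories of $\cI^u$ like the soft potential $\varphi^2$. The probability of avoidance should therefore be close to $\IE[e^{-\langle\cL_\alpha,\varphi^2\rangle}]$, and the capacity close to $m(t)\Gamma(\varphi^2)$. The replacement of thin obstacles by a potential is familiar from homogenization, see \cite{CM}, and $\Gamma(V)$ is, up to normalization, the scattering length of $V$ studied by Kac \cite{Kac}.

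\medskip
The main difficulty lies in the upper bound, where one must rule out cheaper ways of losing capacity on scales below $N$. As in \cite{BBH}, we condition on a skeleton of the walk and use a concentration inequality. Unlike the volume, however, the capacity is not a sum of local terms, and its conditional expectation is not explicit. We bound this expectation from below by means of a trial measure. It is the sum of the equilibrium measures of the pieces of the walk, weighted by the function $(1+GV)^{-1}1$ that appears in the Laplace functional of \cite{Szn13}, see Proposition \ref{prop4.2}. The only information on the capacity of the range that we import is the law of large numbers. For this reason $d=4$ and $d\ge5$ are handled together.

\medskip
The plan is as follows. Section 1 contains notation and two preliminary lemmas. Section 2 studies the rate function. The lower and upper bounds in (\ref{0.5}) are proved in Sections 3 and 4. Section 5 derives (\ref{0.6}) and (\ref{0.7}).

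\medskip
Throughout, $c$ and $c'$ are positive constants that may vary from line to line. They depend only on $d$, unless other parameters are displayed. Unless stated otherwise, $o(1)$ and $\sim$ refer to the limit $t\to\infty$.

\section{Notation and preliminary results}

This section recalls some potential theory, shows that the equilibrium measure of a piece of the range is evenly spread in time, and relates $\Gamma$ to Brownian interlacements. From now on $d\ge4$.

\medskip
We write $P_x$ for the law of $X$ started at $x$, $P=P_0$, and $E_x$, $E$ for the expectations. For functions on $\IZ^d$ we set $(f,h)=\sum_xf(x)h(x)$. The generator of $X$ is denoted by $Q$, its Dirichlet form by $\cE(f)=\frac1{2d}\sum_{\{x,x'\}}(f(x)-f(x'))^2$, where the sum runs over edges, and its Green function by $g$. We also write $g$ for the associated convolution operator.

The following facts are classical, see \cite{LL}. The equilibrium measure of a finite set $A$ is $e_A(x)=1_A(x)P_x[\mbox{$X$ never visits $A$ after its first jump}]$, and its mass is $\Cap(A)$. The function $ge_A$ is at most $1$, equals $1$ on $A$, vanishes at infinity, and satisfies $\cE(ge_A)=\Cap(A)$. The capacity is monotone and subadditive, and
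\begin{align}
\Cap(A)&=\inf\{\cE(f);\ \mbox{$f$ has finite support and $f\ge1$ on $A$}\}\label{1.1}\\
&=\sup\{2(\mu,1)-(\mu,g\mu);\ \mbox{$\mu$ is a measure on $A$}\},\label{1.2}\\
e_{A\cup A'}&\le e_A+e_{A'},\qquad \Cap(A)\ge c\,|A|^{\frac{d-2}d}.\label{1.3}
\end{align}

We denote by $W$ the standard Brownian motion on $\IR^d$, by ${\bf P}_y$ and ${\bf E}_y$ its law and expectation when started at $y$, and by $G(y)=\kappa_d^{-1}|y|^{2-d}$ its Green function. Here $\kappa_d=\frac{d-2}2|S^{d-1}|$. One has
\begin{equation}\label{1.4}
g(x)\sim d\,G(x),\quad\mbox{as $|x|\to\infty$}.
\end{equation}
We write $B(y,r)$ for Euclidean balls and $\langle f,h\rangle=\int fh\,dy$. For $f$ defined on $\IR^d$ we set $f_N(x)=f(x/N)$, $x\in\IZ^d$.

\medskip
We use the law of large numbers in the form
\begin{equation}\label{1.5}
\lim_{t\to\infty}E\Big[\Big|\frac{\Cap(X[0,t])}{m(t)}-1\Big|\Big]=0.
\end{equation}
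In discrete time, the ratio tends to $1$ almost surely and its expectation tends to $1$, by \cite{JO} when $d\ge5$ and by \cite{ASS19} when $d=4$. Since the ratio is non-negative, it converges in $L^1$. Conditioning on the number of jumps gives (\ref{1.5}).

With $N$ and $s$ as in (\ref{0.2}), both of which tend to infinity, we define
\begin{equation}\label{1.6}
Y_v=\frac1N\,X_{dN^2v},\quad v\ge0,\qquad\mbox{and}\qquad\rho=\frac{m(t)}s=\frac{N^{d-2}}{d\,s}.
\end{equation}
By Donsker's theorem $Y$ converges in law to $W$. Time $t$ for $X$ corresponds to time $s$ for $Y$, and $\rho$ is the capacity gained per unit of time of $Y$. Indeed, (\ref{0.1}) shows that
\begin{equation}\label{1.7}
m(\theta\,dN^2)\sim\theta\rho,\quad\mbox{uniformly in $(\log N)^{-2}\le\theta\le\log N$}.
\end{equation}

\begin{lemma}\label{lem1.1} ($T,L>0$)

\smallskip\noindent
Let $A=X[0,TdN^2]$. Split $[0,TdN^2]$ into $M=\lceil\log N\rceil$ closed intervals of equal length, and let $A^1,\dots,A^M$ be the ranges of $X$ on these intervals. Then
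\begin{align}
&\sup_f\Big|\frac1\rho\sum_{j=1}^M\Cap(A^j)\max_{A^j}f_N-\int_0^Tf(Y_v)\,dv\Big|\quad\mbox{and}\label{1.8}\\
&\sup_f\Big|\frac1\rho\,(e_A,f_N)-\int_0^Tf(Y_v)\,dv\Big|\label{1.9}
\end{align}
tend to $0$ in $P_x$-probability, uniformly in $x$. The suprema run over all $L$-Lipschitz functions $f:\IR^d\to[0,L]$.
\end{lemma}

\begin{proof}
The class of functions is translation invariant, so we may take $x=0$. By Donsker's theorem, $\omega=\max_j{\rm diam}(A^j)/N$ tends to $0$ in probability. By (\ref{1.5}) and (\ref{1.7}),
\[
R=\sum_{j=1}^M\Big|\frac{\Cap(A^j)}\rho-\frac TM\Big|\quad\mbox{tends to $0$ in $L^1$}.
\]
The quantity (\ref{1.8}) is at most $LR+LT\omega$, which proves the first claim.

By (\ref{1.3}), the measure $\sum_je_{A^j}-e_A$ is non-negative. By (\ref{1.5}) and (\ref{1.7}), its expected mass is $o(\rho)$. Moreover, $(e_{A^j},f_N)$ differs from $\Cap(A^j)\max_{A^j}f_N$ by at most $L\omega\,\Cap(A^j)$. The second claim thus follows from the first.
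\end{proof}

We turn to the functional $\Gamma$. Let $2^*=\frac{2d}{d-2}$, and let $\cH$ be the set of $\psi\in L^{2^*}(\IR^d)$ with $\nabla\psi\in L^2(\IR^d)$ and $0\le\psi\le1$. The Sobolev inequality gives $\|\psi\|_{2^*}^2\le cD(\psi)$ on $\cH$. By cutting off and mollifying, one sees that the infimum in (\ref{0.3}) may be taken over $\cH$. It is also clear from (\ref{0.3}) that
\begin{equation}\label{1.10}
\Gamma(V)\le\|V\|_1\qquad\mbox{and}\qquad|\Gamma(V)-\Gamma(V')|\le\|V-V'\|_1.
\end{equation}

\begin{lemma}\label{lem1.2} ($V\ge0$ bounded, measurable, with compact support)

\smallskip\noindent
Let $w(y)={\bf E}_y[\exp\{-\int_0^\infty V(W_v)\,dv\}]$ and $\psi=1-w$. Then $\psi=G(Vw)$, this function belongs to $\cH$, and its Lipschitz constant is at most $c(\|V\|_\infty+\|V\|_1)$. Moreover,
\begin{equation}\label{1.11}
\Gamma(V)=D(\psi)+\langle V,w^2\rangle=\langle V,w\rangle=2\langle V,w\rangle-\langle V,w^2\rangle-\langle Vw,G(Vw)\rangle,
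\end{equation}
and the occupation-time measure of Brownian interlacements at level $\alpha$ satisfies
\begin{equation}\label{1.12}
\IE\big[\exp\{-\langle\cL_\alpha,V\rangle\}\big]=\exp\{-\alpha\Gamma(V)\}.
\end{equation}
\end{lemma}

Since $w=(1+GV)^{-1}1$, formula (\ref{1.12}) is Proposition 2.6 of \cite{Szn13} for the potential $-V$. Because of the sign, no smallness assumption is needed.

\begin{proof}
We have $1-e^{-\int_0^\infty V(W_v)dv}=\int_0^\infty V(W_v)\,e^{-\int_v^\infty V(W_{v'})dv'}dv$, so the Markov property gives $\psi=G(Vw)$. The bound $|\nabla G(y)|\le c|y|^{1-d}$ yields the Lipschitz estimate and shows that $\psi\in\cH$. Since $-\frac12\Delta\psi=Vw$,
\[
D(\psi)=\langle Vw,G(Vw)\rangle=\langle V,w(1-w)\rangle,
\]
so the last three expressions in (\ref{1.11}) agree. If $\psi+\chi\in\cH$, the terms linear in $\chi$ cancel, and
\[
D(\psi+\chi)+\langle V,(w-\chi)^2\rangle=D(\psi)+\langle V,w^2\rangle+D(\chi)+\langle V,\chi^2\rangle.
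\]
Hence $\psi$ is a minimizer, and (\ref{1.11}) holds.

Let $e$ be the Brownian equilibrium measure of a closed ball containing the support of $V$. By (2.25) of \cite{Szn13}, the trajectories that enter this ball, viewed from their entrance time, form a Poisson process with intensity $\alpha\int e(dy){\bf P}_y$. The left side of (\ref{1.12}) is therefore $\exp\{-\alpha\int\psi\,de\}$. Finally, $\int\psi\,de=\langle Vw,Ge\rangle=\langle V,w\rangle$, because $Ge=1$ on the ball.
\end{proof}

\section{The rate function}

In this section we establish the properties of $I$ that will be used later, as well as a duality lemma. We write $\cN=\{\varphi\in H^1(\IR^d);\ \|\varphi\|_2=1\}$, and
\begin{equation}\label{2.1}
F(\varphi,\psi)=D(\psi)+\langle\varphi^2,(1-\psi)^2\rangle,\quad\mbox{for $\varphi\in\cN$, $\psi\in\cH$}.
\end{equation}

\begin{proposition}\label{prop2.1}
The function $I$ is finite, non-increasing and continuous on $(0,1]$. With $\nu=\max(2,d-4)/(d-2)$, one has
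\begin{align}
&I(b)\ge c\,(1-b)^\nu\ \mbox{ for $0<b\le1$},\qquad I(b)\le c'(1-b)^\nu\ \mbox{ for $\tfrac12\le b\le1$},\label{2.2}\\
&\lim_{b\to0}\ (b/\kappa_d)^{\frac2{d-2}}\,I(b)=\lambda_d.\label{2.3}
\end{align}
\end{proposition}

\begin{proof}
Monotonicity is clear, and $I(1)=0$ by (\ref{1.10}). We start with the upper bounds. Let $a\in(0,1]$ and $\ell>0$. On $B(0,\ell)$, let $\varphi$ be the principal Dirichlet eigenfunction with squared norm $a$. Place the remaining mass $1-a$ in a very large disjoint ball, at an arbitrarily small cost in $D(\varphi)$. Take $\psi=\theta\min(1,(\ell/|y|)^{d-2})$, where $\theta=a/(a+\kappa_d\ell^{d-2})$. Then
\[
F(\varphi,\psi)\le\theta^2\kappa_d\ell^{d-2}+a(1-\theta)^2+1-a=1-\frac{a^2}{a+\kappa_d\ell^{d-2}},
\]
so $I$ is at most $\lambda_da\ell^{-2}$ at this point. The choice $a=1$ gives
\begin{equation}\label{2.4}
I(b)\le\lambda_d\big(\kappa_d(1-b)/b\big)^{\frac2{d-2}},\qquad0<b<1.
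\end{equation}
For $\frac12\le b<1$, the choice $a=\kappa_d\ell^{d-2}=2(1-b)$ gives $I(b)\le c'(1-b)^{\frac{d-4}{d-2}}$. This proves finiteness and the upper bounds in (\ref{2.2}) and (\ref{2.3}).

\smallskip
For the lower bound in (\ref{2.2}), set $q=\max(2^*,d/2)$, $\vartheta=\frac d{2q}\le1$ and $\sigma=\frac{2^*}{2q}\le\frac12$. For $\varphi\in\cN$, interpolation between $L^2$ and $L^{2^*}$ gives $\|\varphi^2\|_{q/(q-1)}\le cD(\varphi)^\vartheta$. For $\psi\in\cH$ we have $\|\psi\|_q^q\le\|\psi\|_{2^*}^{2^*}$, because $\psi\le1$. By H\"older's inequality,
\begin{equation}\label{2.5}
1-F(\varphi,\psi)+D(\psi)=\langle\varphi^2,2\psi-\psi^2\rangle\le c\,D(\varphi)^\vartheta D(\psi)^\sigma.
\end{equation}
If $F=F(\varphi,\psi)<1$, then $D(\psi)>0$ and the left side is at least $(1-F)^{1-\sigma}D(\psi)^\sigma$. Hence $D(\varphi)\ge c(1-F)^{(1-\sigma)/\vartheta}$. Since $(1-\sigma)/\vartheta=\nu$, this proves (\ref{2.2}).

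\smallskip
Continuity at $1$ follows from (\ref{2.2}). Now let $b\in[b_0,b_1]\subset(0,1)$, and let $\varphi$ be admissible for $I(b)$ with $D(\varphi)\le I(b_0)+1$. By (\ref{2.5}) there is $\eta>0$, depending only on $d,b_0,b_1$, such that $D(\psi)\ge\eta$ whenever $F(\varphi,\psi)\le(1+b_1)/2$. For $\ell<1$, replace $(\varphi,\psi)$ by $(\ell^{-d/2}\varphi(\cdot/\ell),\psi(\cdot/\ell))$. This multiplies $D(\varphi)$ by $\ell^{-2}$ and lowers $F$ by $(1-\ell^{d-2})D(\psi)$. Therefore, for $\ell$ close to $1$ and all $b\in[b_0,b_1]$,
\[
I(b)\le I\big(b-(1-\ell^{d-2})\eta\big)\le\ell^{-2}I(b),
\]
and $I$ is continuous on $(0,1)$.

\smallskip
It remains to prove the lower bound in (\ref{2.3}). Fix $\theta\in(0,1)$. For small $b$, choose $\varphi\in\cN$ and $\psi\in\cH$ with $D(\varphi)\le I(b)+1$ and $F(\varphi,\psi)\le(1+\theta)b$. Let $O=\{\psi>1-\theta\}$. Symmetric decreasing rearrangement does not increase $D$, see \cite{LiLo}, and the rearrangement of $\psi$ is at least $1-\theta$ on the centered ball of volume $|O|$. Hence
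\[
|O|\le|B(0,r)|,\quad\mbox{where }\ \kappa_dr^{d-2}=\frac{(1+\theta)\,b}{(1-\theta)^2}.
\]
We also have $\int_{O^c}\varphi^2\le2b/\theta^2$. Let $\varphi^*$ be the rearrangement of $|\varphi|$, and $\widetilde\varphi=r^{d/2}\varphi^*(r\,\cdot)\in\cN$. Then $\int_{|y|>1}\widetilde\varphi^2\le2b/\theta^2$, and $D(\widetilde\varphi)\le r^2(I(b)+1)$, which stays bounded by (\ref{2.4}). By Rellich's theorem, any sequence $b\to0$ has a subsequence along which $\widetilde\varphi$ converges in $L^2$ to an element of $\cN$ that vanishes outside the unit ball. Lower semicontinuity of $D$ gives $\liminf_{b\to0}r^2I(b)\ge\lambda_d$. We conclude by letting $\theta\to0$.
\end{proof}

For a bounded measurable $f\ge0$ on $\IR^d$, the bottom of the spectrum of $-\frac12\Delta+f$ is
\begin{equation}\label{2.6}
\Lambda(f)=\inf\{D(\varphi)+\langle f,\varphi^2\rangle;\ \varphi\in\cN\}\in[0,\|f\|_\infty].
\end{equation}
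The next lemma provides a Lagrange multiplier with a bound that does not depend on $f$.

\begin{lemma}\label{lem2.2} ($f\ge0$ bounded and measurable, $a\in\IR$, $\delta,J>0$)

\smallskip\noindent
Assume that $D(\varphi)\ge J$ for all $\varphi\in\cN$ with $\langle f,\varphi^2\rangle\le a+\delta$. Then $\Lambda(\lambda f)-\lambda a\ge J$ for some $\lambda\in[0,J/\delta]$.
\end{lemma}

\begin{proof}
Let $C$ be the set of $(x,y)\in\IR^2$ such that $x\ge\langle f,\varphi^2\rangle$ and $y\ge D(\varphi)$ for some $\varphi\in\cN$. It is convex, because $D(|\varphi|)$ is a convex function of $\varphi^2$, see \cite{LiLo}. It does not meet the quadrant $\{x<a+\delta,\,y<J\}$. Hence there are $p,q\ge0$, not both zero, with $p(x-a-\delta)+q(y-J)\ge0$ on $C$. We need $\lambda\in[0,J/\delta]$ such that $y+\lambda(x-a)\ge J$ on $C$.

If $p\le qJ/\delta$, then $\lambda=p/q$ works. Otherwise take $\lambda=J/\delta$ and $\theta=\lambda q/p\le1$. On $C$ we then have $\lambda(x-a)\ge J+\theta(J-y)$, so that $y+\lambda(x-a)\ge J+(1-\theta)y\ge J$.
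\end{proof}

\section{The lower bound}

We now show that a walk following the profile $\varphi^2$ has capacity at most about $m(t)\Gamma(\varphi^2)$. This gives one half of (\ref{0.5}).

\begin{theorem}\label{theo3.1} ($0<b<1$)
\begin{equation}\label{3.1}
\liminf_{t\to\infty}\ \frac1s\log P\big[\Cap(X[0,t])\le b\,m(t)\big]\ge-I(b).
\end{equation}
\end{theorem}

The proof rests on a deterministic inequality, which improves on subadditivity by taking screening into account.

\begin{lemma}\label{lem3.2} ($\psi\in C_c^\infty(\IR^d)$, $0\le\psi\le1$, $f=(1-\psi)^2$, $0<\delta<1$)

\smallskip\noindent
For any finite family of non-empty finite sets $A_i\subset\IZ^d$,
\begin{equation}\label{3.2}
\begin{split}
\Cap\Big(\bigcup_iA_i\Big)\le\ &\cE(\psi_N)+\frac1{(1-\delta)^2}\sum_i\Cap(A_i)\max_{A_i}f_N\\
&+\frac{c(\psi,\delta)}{N^2}\sum_i\Cap(A_i)^{\frac d{d-2}}.
\end{split}
\end{equation}
\end{lemma}

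\begin{proof}
Let $h_i=(ge_{A_i}-\delta)_+/(1-\delta)$. This function takes values in $[0,1]$, equals $1$ on $A_i$, and satisfies $\cE(h_i)\le(1-\delta)^{-2}\Cap(A_i)$. Its support $S_i$ is finite, and
\[
\delta\,\Cap(S_i)\le(e_{S_i},ge_{A_i})=(ge_{S_i},e_{A_i})\le\Cap(A_i).
\]
By (\ref{1.3}), it follows that $(h_i,1)\le|S_i|\le c(\delta)\Cap(A_i)^{\frac d{d-2}}$.

Set $a_i=\max_{A_i}(1-\psi_N)$ and $h=\max_ia_ih_i$. Then $\psi_N+h\ge1$ on $\bigcup_iA_i$, so by (\ref{1.1})
\[
\Cap\Big(\bigcup_iA_i\Big)\le\cE(\psi_N)+\cE(h)-2(Q\psi_N,h).
\]
The increment of $h$ along an edge is at most the largest increment of the $a_ih_i$, whence $\cE(h)\le\sum_ia_i^2\cE(h_i)$. Finally, $|Q\psi_N|\le c(\psi)N^{-2}$ and $(h,1)\le\sum_i(h_i,1)$.
\end{proof}

\noindent{\it Proof of Theorem \ref{theo3.1}.}
Smooth compactly supported functions are dense in $\cN$, and $I$ is continuous. In view of (\ref{1.10}), it therefore suffices to bound the left side of (\ref{3.1}) from below by $-D(\varphi)$, whenever $\varphi\in\cN$ and $\psi\in\cH$ are smooth, compactly supported, and satisfy $F(\varphi,\psi)<b$. Set $f=(1-\psi)^2$ and $a=\langle f,\varphi^2\rangle$, and let $\delta\in(0,1)$ be so small that
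\begin{equation}\label{3.3}
D(\psi)+(1-\delta)^{-2}(a+4\delta)<b.
\end{equation}

Let $U$ be an open ball containing the origin and the support of $\varphi$. The Donsker--Varadhan lower bound \cite{DV76} states that
\[
\liminf_{T\to\infty}\frac1T\log{\bf P}_0\Big[W[0,T]\subset U,\ \int_0^Tf(W_v)\,dv<T(a+\delta)\Big]\ge-D(\varphi).
\]
Choose $r\in(0,1)$ such that $f$ varies by at most $\delta$ over distances at most $r$. Moving the starting point within $B(0,r)$ then changes the time average of $f$ by at most $\delta$. From any point within distance $1$ of $U$, Brownian motion lies in the interior of $B(0,r)$ one unit of time later with probability at least $c(U,r)$. We can thus fix a large $T$ such that
\begin{equation}\label{3.4}
\inf_{|y|\le r}{\bf P}_y\Big[\int_0^Tf(W_v)\,dv<T(a+3\delta),\ |W_T|<r\Big]\ge2e^{-T(D(\varphi)+\delta)}.
\end{equation}

With $A^1,\dots,A^M$ as in Lemma \ref{lem1.1}, consider the event
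\begin{equation}\label{3.5}
|Y_T|\le r,\qquad\sum_j\Cap(A^j)\max_{A^j}f_N\le T\rho\,(a+4\delta),\qquad\sum_j\Cap(A^j)\le2T\rho.
\end{equation}
The event in (\ref{3.4}) is open. We apply Donsker's theorem along convergent sequences of starting points, and (\ref{1.8}) to the functions $f$ and $1$. This shows that for large $t$ and all $|x|\le rN$, the event (\ref{3.5}) has $P_x$-probability at least $e^{-T(D(\varphi)+\delta)}$.

Let $n=\lceil s/T\rceil$. By the Markov property, with probability at least $e^{-nT(D(\varphi)+\delta)}$, the event (\ref{3.5}) occurs in each of the first $n$ consecutive time intervals of length $T$ of $Y$. In that case, Lemma \ref{lem3.2} applied to the resulting $nM$ sets gives
\[
\Cap(X[0,t])\le\cE(\psi_N)+\frac{a+4\delta}{(1-\delta)^2}\,nT\rho+c(\psi,\delta)\,\frac{(2T\rho)^{\frac2{d-2}}}{N^2}\,2nT\rho.
\]
Here $\cE(\psi_N)=\frac1dN^{d-2}(D(\psi)+o(1))=m(t)(D(\psi)+o(1))$, while $nT\rho\sim m(t)$ and $\rho=o(N^{d-2})$. By (\ref{3.3}), the right side is at most $b\,m(t)$ for large $t$. Since $nT\sim s$ and $\delta$ is arbitrarily small, the claim follows. \hfill$\square$

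\section{The upper bound}

In this section we complete the proof of the main result.

\begin{theorem}\label{theo4.1} ($d\ge4$, $0<b<1$)
\begin{equation}\label{4.1}
\lim_{t\to\infty}\ \frac1{s_t}\log P\big[\Cap(X[0,t])\le b\,m(t)\big]=-I(b).
\end{equation}
\end{theorem}

Only the upper bound remains to be shown. We fix $\delta>0$ with $b+13\delta<1$, and set
\begin{equation}\label{4.2}
J=I(b+13\delta)>0,\qquad\overline\lambda=J/\delta.
\end{equation}
We then fix $\ve\in(0,\frac12)$ such that $1/\ve$ is an integer and
\begin{equation}\label{4.3}
8\ve\overline\lambda\le\delta,\qquad2\ve J\le\delta^2.
\end{equation}
A last parameter $K\ge1$ will be chosen in Proposition \ref{prop4.3}.

\medskip
Let $\tau=\ve\,dN^2$ and $k=\lfloor s/\ve\rfloor$, so that $k\tau\le t$. For $0\le i<k$, the $i$-th {\it block} is the path of $X$ on $[i\tau,(i+1)\tau]$. Its trimmed range is $A_i'=X[(i+\ve)\tau,(i+1-\ve)\tau]$. We call the block {\it good} when
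\begin{equation}\label{4.4}
\sup_{i\tau\le v\le(i+1)\tau}|X_v-X_{i\tau}|\le KN\qquad\mbox{and}\qquad\Cap(A_i')\le2\ve\rho.
\end{equation}
We put $A_i=A_i'$ for good blocks and $A_i=\emptyset$ otherwise, and we define
\begin{equation}\label{4.5}
e_i=e_{A_i},\qquad Z=\Cap\Big(\bigcup_{i<k}A_i\Big)\le\Cap(X[0,t]).
\end{equation}
Let $\cG$ be the $\sigma$-algebra generated by the skeleton $(X_{i\tau})_{0\le i\le k}$. Given $\cG$, the blocks are independent bridges. The potential seen by the interlacements will be the $\cG$-measurable function $V$ on $\IR^d$ given by
\begin{equation}\label{4.6}
V(y)=\frac{N^d}{m(t)}\ \overline e(\lfloor Ny\rfloor),\qquad\mbox{where }\ \overline e=E\Big[\sum_{i<k}e_i\,\Big|\,\cG\Big],
\end{equation}
and integer parts are taken coordinatewise. By (\ref{4.4}), the support of $V$ lies within distance $K+1$ of the points $X_{i\tau}/N$, when $t$ is large.

\medskip
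The theorem follows from two propositions. The first compares the capacity with the Laplace exponent $\Gamma(V)$.

\begin{proposition}\label{prop4.2} ($K\ge1$)

\smallskip\noindent
For large $t$, almost surely,
\begin{align}
&\|V\|_1\le2,\qquad\|V\|_\infty\le c(\ve,K),\label{4.7}\\
&E[Z\,|\,\cG]\ge\big(\Gamma(V)-\delta\big)\,m(t).\label{4.8}
\end{align}
\end{proposition}

The second shows that the equilibrium measures obey the same exponential bound as the occupation measure.

\begin{proposition}\label{prop4.3}
One can choose $K$ so that the following holds. For each $L>0$, when $t$ is large, all $L$-Lipschitz functions $f:\IR^d\to[0,\overline\lambda]$ satisfy
\begin{equation}\label{4.9}
E\Big[\exp\Big\{-\frac1\rho\sum_{i<k}(e_i,f_N)\Big\}\Big]\le e^{-s(\Lambda(f)-\delta)}.
\end{equation}
\end{proposition}

We first derive the theorem from these two statements.

\medskip\noindent{\it Proof of Theorem \ref{theo4.1}.}
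Take $K$ as in Proposition \ref{prop4.3}, and let $t$ be large. By monotonicity, subadditivity and (\ref{4.4}), modifying one block changes $Z$ by at most $2\ve\rho$. We apply the bounded differences inequality \cite{McD} conditionally on $\cG$. Since $m(t)=\rho s$ and $k\le s/\ve$, it gives
\[
P\big[Z\le E[Z|\cG]-\delta m(t)\big]\le\exp\Big\{-\frac{2\delta^2m(t)^2}{k(2\ve\rho)^2}\Big\}\le e^{-\frac{\delta^2s}{2\ve}}\le e^{-Js}.
\]
Let $\mathcal S$ be the event that $|X_{i\tau}|\le s^2N$ for all $i\le k$. Each coordinate of $X$ satisfies $E[e^{\pm X^j_t/N}]\le e^s$, so Doob's inequality yields $P[\mathcal S^c]\le2d\,e^{s-s^2/\sqrt d}\le e^{-Js}$. Together with (\ref{4.5}) and (\ref{4.8}), this shows that
\begin{equation}\label{4.10}
P\big[\Cap(X[0,t])\le b\,m(t)\big]\le2e^{-Js}+P\big[\mathcal S,\ \Gamma(V)\le b+2\delta\big].
\end{equation}

Our next task is to cover the last event by few events that are linear in $\overline e$. On this event, let $\psi$ be the function attached to $V$ in Lemma \ref{lem1.2}. It satisfies
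\begin{equation}\label{4.11}
D(\psi)+\langle V,(1-\psi)^2\rangle\le b+2\delta<1,
\end{equation}
and by (\ref{4.7}) it is $L$-Lipschitz for some $L=L(\ve,K)\ge1$. If $\psi(y)>\delta$, then $\psi>\delta/2$ on $B(y,\frac\delta{2L})$. Since $\|\psi\|_{2^*}\le c$, the set $\{\psi>\delta\}$ meets at most $n_0=n_0(\delta,L)$ of the unit cubes $z+[0,1]^d$, $z\in\IZ^d$. In addition, $\psi(y)\le GV(y)\le c\,{\rm dist}(y,{\rm supp}\,V)^{2-d}$, so these cubes are contained in $B(0,2s^2)$.

Hence $(\psi-\delta)_+$ belongs to the deterministic set $\Psi$ of $L$-Lipschitz functions $\chi:\IR^d\to[0,1]$, with $D(\chi)\le1$, that vanish outside a union of at most $n_0$ unit cubes of the above form contained in $B(0,2s^2)$. There are at most $c(n_0)s^{2dn_0}$ choices for the cubes. We apply the Arzel\`a--Ascoli theorem on each cube, and also sort the functions by the value of $D$. This splits $\Psi$ into at most $c(\delta,L)s^{2dn_0}=e^{o(s)}$ classes, such that two functions $\chi,\chi'$ in the same class satisfy
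\[
\|\chi-\chi'\|_\infty\le\delta\qquad\mbox{and}\qquad|D(\chi)-D(\chi')|\le\delta.
\]
We fix one representative in each class.

The representative $\chi$ of the class of $(\psi-\delta)_+$ satisfies $\|\chi-\psi\|_\infty\le2\delta$ and $D(\chi)\le D(\psi)+\delta$. Set $f=(1-\chi)^2$. By (\ref{4.11}) and $\|V\|_1\le2$, we find that $D(\chi)+\langle V,f\rangle\le b+11\delta$. Since $f$ is $2L$-Lipschitz, $\langle V,f\rangle$ differs from $(\overline e,f_N)/m(t)$ by at most $cL/N\le\delta$. We have shown that on the last event of (\ref{4.10}), one of the representatives $\chi$ satisfies
\begin{equation}\label{4.12}
(\overline e,f_N)\le a\,m(t),\qquad\mbox{where $f=(1-\chi)^2$ and $a=b+12\delta-D(\chi)$}.
\end{equation}

We now fix $\chi$ and bound the probability of (\ref{4.12}). If $\varphi\in\cN$ and $\langle f,\varphi^2\rangle\le a+\delta$, then $\Gamma(\varphi^2)\le F(\varphi,\chi)\le b+13\delta$, and so $D(\varphi)\ge J$. Lemma \ref{lem2.2} provides $\lambda\in[0,\overline\lambda]$ with $\Lambda(\lambda f)-\lambda a\ge J$. We use in turn Chebyshev's inequality, the conditional Jensen inequality, and (\ref{4.9}) for the $2\overline\lambda L$-Lipschitz function $\lambda f$:
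\[
\begin{split}
P\big[(\overline e,f_N)\le a\,m(t)\big]&\le e^{\lambda as}\,E\Big[\exp\Big\{-\frac\lambda\rho(\overline e,f_N)\Big\}\Big]\\
&\le e^{\lambda as}\,E\Big[\exp\Big\{-\frac\lambda\rho\sum_{i<k}(e_i,f_N)\Big\}\Big]\le e^{-s(J-\delta)}.
\end{split}
\]
Summing over the $e^{o(s)}$ representatives and returning to (\ref{4.10}), we obtain
\[
\limsup_{t\to\infty}\frac1s\log P\big[\Cap(X[0,t])\le b\,m(t)\big]\le-I(b+13\delta)+\delta.
\]
We let $\delta\to0$ and use the continuity of $I$. Together with Theorem \ref{theo3.1}, this proves (\ref{4.1}). \hfill$\square$

\medskip
It remains to prove the two propositions.

\medskip\noindent{\it Proof of Proposition \ref{prop4.2}.}
By (\ref{4.4}), $\sum_i(e_i,1)\le2\ve\rho k\le2m(t)$, which gives $\|V\|_1\le2$.

To bound $\|V\|_\infty$, write $q_v(x)=P[X_v=x]$, and suppose that $X_{i\tau}=x$ and $X_{(i+1)\tau}=x'$. If $|x-x'|>KN$, then $e_i=0$. Otherwise, the local central limit theorem gives, for large $t$,
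\[
q_\tau(x'-x)\ge c(\ve,K)N^{-d}\qquad\mbox{and}\qquad\sup q_{\ve\tau}\le c(\ve)N^{-d}.
\]
Let $A=X[0,\tau']$, with $\tau'=(1-2\ve)\tau$. We drop the first condition in (\ref{4.4}) and sum over the position $x''$ of the bridge at time $(i+\ve)\tau$. For $z\in\IZ^d$, this yields
\[
\begin{split}
E[e_i(z)|\cG]&\le\sum_{x''}\frac{q_{\ve\tau}(x''-x)}{q_\tau(x'-x)}\,E\big[e_A(z-x'')\,q_{\ve\tau}(x'-x''-X_{\tau'});\ \Cap(A)\le2\ve\rho\big]\\
&\le c(\ve,K)\,N^{-d}\rho,
\end{split}
\]
because $\sum_{x''}e_A(z-x'')=\Cap(A)$. Since $k\rho\le m(t)/\ve$, summing over $i$ completes the proof of (\ref{4.7}).

\smallskip
We turn to (\ref{4.8}). Let $w$ be the function attached to $V$ in Lemma \ref{lem1.2}. It is $\cG$-measurable, takes values in $[0,1]$, and is $c(\ve,K)$-Lipschitz. We insert the measure $\mu=\sum_iw_Ne_i$, which lives on $\bigcup_iA_i$, in (\ref{1.2}). For the diagonal terms of $(\mu,g\mu)$, the bounds $2w_N(x)w_N(x')\le w_N(x)^2+w_N(x')^2$ and $ge_i\le1$ give
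\[
\big(w_Ne_i,g(w_Ne_i)\big)\le(w_N^2e_i,ge_i)\le(e_i,w_N^2).
\]
For $i\ne j$, the measures $e_i$ and $e_j$ are independent given $\cG$. The conditional expectation of the sum of the off-diagonal terms is therefore at most $(w_N\overline e,g(w_N\overline e))$. Hence
\begin{equation}\label{4.13}
E[Z|\cG]\ge2(\overline e,w_N)-(\overline e,w_N^2)-\big(w_N\overline e,g(w_N\overline e)\big).
\end{equation}
Set $\widehat w(y)=w_N(\lfloor Ny\rfloor)$ and $\widehat G(y,y')=m(t)\,g(\lfloor Ny\rfloor-\lfloor Ny'\rfloor)$. After division by $m(t)$, the right side of (\ref{4.13}) equals
\begin{equation}\label{4.14}
2\langle V,\widehat w\rangle-\langle V,\widehat w^2\rangle-\iint(V\widehat w)(y)\,\widehat G(y,y')\,(V\widehat w)(y')\,dy\,dy'.
\end{equation}
Recall that $m(t)=N^{d-2}/d$. By (\ref{1.4}), for each $\eta>0$, the difference $\widehat G(y,y')-G(y-y')$ tends to $0$ uniformly on $\{|y-y'|\ge\eta\}$. Moreover,
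\[
\sup_y\int_{|y'-y|<\eta}\big(\widehat G(y,y')+G(y-y')\big)\,dy'\le c\,(\eta^2+N^{-2}),
\]
and $\|\widehat w-w\|_\infty\le c(\ve,K)/N$. Using (\ref{4.7}), and letting $t\to\infty$ and then $\eta\to0$, we see that (\ref{4.14}) differs from
\[
2\langle V,w\rangle-\langle V,w^2\rangle-\langle Vw,G(Vw)\rangle
\]
by a quantity that tends to $0$, uniformly over all skeletons. By (\ref{1.11}), this last expression equals $\Gamma(V)$, and (\ref{4.8}) follows. \hfill$\square$

\medskip\noindent{\it Proof of Proposition \ref{prop4.3}.}
We begin with Brownian motion. Let $0\le f\le\overline\lambda$, so that $0\le\Lambda(f)\le\overline\lambda$, and let $T\ge2$. The Feynman--Kac semigroup of $f$ has norm $e^{-v\Lambda(f)}$ on $L^2(\IR^d)$ at time $v$. We discard the potential during the first unit of time, and apply the Cauchy--Schwarz inequality to the heat kernel at time $1$ and the image of $1_{B(y,T^2)}$ under the semigroup at time $T-1$. This gives
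\[
{\bf E}_y\big[e^{-\int_0^Tf(W_v)dv}\big]\le{\bf P}_0\big[|W_T|>T^2\big]+c\,T^de^{-(T-1)\Lambda(f)}.
\]
The first term is at most $2d\,e^{-T^3/(2d)}$. We can thus fix an integer $T$, depending only on $d$, $\delta$ and $\overline\lambda$, such that $e^{T\delta/4}\ge3$ and, for all such $f$,
\begin{equation}\label{4.15}
\sup_y{\bf E}_y\big[e^{-\int_0^Tf(W_v)dv}\big]\le e^{-T(\Lambda(f)-\delta/4)}.
\end{equation}
We then choose $K$ so large that
\begin{equation}\label{4.16}
\frac T\ve\,{\bf P}_0\Big[\sup_{v\le\ve}|W_v|\ge K\Big]\le e^{-T\overline\lambda}.
\end{equation}

Now fix $L$ and consider the first $T/\ve$ blocks. In the next three displays, the terms $o(1)$ are deterministic and uniform in the starting point $x$ and in the $L$-Lipschitz function $f:\IR^d\to[0,\overline\lambda]$. We apply (\ref{1.9}) to each trimmed block, with $f$ and with the constant function $1$. Combined with (\ref{4.16}) and Donsker's theorem, this shows that outside an event of $P_x$-probability at most $e^{-T\overline\lambda}+o(1)$, all these blocks are good and
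\[
\frac1\rho\sum_{i<T/\ve}(e_i,f_N)\ge\int_0^Tf(Y_v)\,dv-2\ve T\overline\lambda-o(1).
\]
The term $2\ve T\overline\lambda$ accounts for the trimming, and it is at most $T\delta/4$ by (\ref{4.3}). The functionals $\exp\{-\int_0^Tf(\omega_v)dv\}$ of a path $\omega$ are bounded by $1$ and $TL$-Lipschitz for the supremum norm. Donsker's theorem therefore gives
\[
E_x\big[e^{-\int_0^Tf(Y_v)dv}\big]\le{\bf E}_{x/N}\big[e^{-\int_0^Tf(W_v)dv}\big]+o(1).
\]
With (\ref{4.15}) and $\Lambda(f)\le\overline\lambda$, we conclude that for large $t$
\[
\begin{split}
\sup_xE_x\Big[\exp\Big\{-\frac1\rho\sum_{i<T/\ve}(e_i,f_N)\Big\}\Big]&\le e^{-T(\Lambda(f)-\delta/2)}+e^{-T\overline\lambda}+o(1)\\
&\le3e^{-T(\Lambda(f)-\delta/2)}\le e^{-T(\Lambda(f)-3\delta/4)}.
\end{split}
\]
If $\Lambda(f)\le\delta$, then (\ref{4.9}) is trivial. Otherwise, we apply the Markov property to the $\lfloor k\ve/T\rfloor\ge s/T-2$ complete groups of $T/\ve$ blocks. The left side of (\ref{4.9}) is then at most $\exp\{-(s-2T)(\Lambda(f)-3\delta/4)\}$. This yields (\ref{4.9}) as soon as $s\delta\ge8T\overline\lambda$. \hfill$\square$

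\section{Small capacities and interlacement traps}

Theorem \ref{theo4.1}, applied on shorter time intervals, also controls capacities much smaller than $m(t)$. We first prove (\ref{0.6}), and then turn to the survival of the walk among random interlacements.

\begin{theorem}\label{theo5.1} ($d\ge4$, $r=r_t\to\infty$, $r_t/N_t\to0$)
\begin{equation}\label{5.1}
\lim_{t\to\infty}\ \frac{d\,r^2}t\,\log P\Big[\Cap(X[0,t])\le\frac{\kappa_d}d\,r^{d-2}\Big]=-\lambda_d.
\end{equation}
\end{theorem}

\begin{proof}
Let $\theta\in(0,1)$. The capacity of $B(0,\theta r)\cap\IZ^d$ is equivalent to $\kappa_d(\theta r)^{d-2}/d$, see \cite{LL}. Since $r\to\infty$ and $t/r^2\to\infty$, the classical confinement estimate gives
\[
\log P\big[X[0,t]\subset B(0,\theta r)\big]\sim-\frac{\lambda_d\,t}{d\,\theta^2r^2}.
\]
(It follows from Donsker's theorem and the Markov property, as in Section 3.) Letting $\theta\to1$, we obtain the lower bound.

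For the upper bound, fix $b\in(0,1)$, and define $t'\ge3$ by $b\,m(t')=\kappa_dr^{d-2}/d$. Then $t'\to\infty$ and $N_{t'}=(\kappa_d/b)^{\frac1{d-2}}r$. Since $m(t')/m(t)\to0$ and $m(v)/v$ is non-increasing, we have $t/t'\to\infty$. The capacities of the ranges on the intervals $[jt',(j+1)t']$ are i.i.d. Those with $(j+1)t'\le t$ are at most $\Cap(X[0,t])$. By Theorem \ref{theo4.1}, the logarithm in (\ref{5.1}) is thus at most
\[
\Big\lfloor\frac t{t'}\Big\rfloor\log P\big[\Cap(X[0,t'])\le b\,m(t')\big]\sim-\frac{t\,I(b)}{dN_{t'}^2}=-\frac t{d\,r^2}\,(b/\kappa_d)^{\frac2{d-2}}I(b).
\]
We conclude by letting $b\to0$ and using (\ref{2.3}).
\end{proof}

The random interlacement $\cI^u$ avoids a finite set $A$ with probability $e^{-u\,\Cap(A)}$, see \cite{Szn10}. The annealed probability that the walk has not hit $\cI^u$ by time $t$ is therefore
\begin{equation}\label{5.2}
S(t,u)=P\otimes\IP\big[X[0,t]\cap\cI^u=\emptyset\big]=E\big[e^{-u\,\Cap(X[0,t])}\big].
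\end{equation}

\begin{corollary}\label{cor5.2} ($d\ge4$, $u>0$, $\beta>0$)
\begin{align}
&\lim_{t\to\infty}\ t^{-\frac{d-2}d}\log S(t,u)=-\Big(\frac{u\,\kappa_d}2\Big)^{\frac2d}\Big(\frac{\lambda_d}{d-2}\Big)^{1-\frac2d},\label{5.3}\\
&\lim_{t\to\infty}\ \frac1{s_t}\log S\Big(t,\frac{\beta s_t}{m(t)}\Big)=-\inf_{0<b\le1}\{\beta b+I(b)\}.\label{5.4}
\end{align}
Moreover, $\beta_c=\inf_{0<b<1}I(b)/(1-b)$ is positive and finite. The limit in (\ref{5.4}) equals $-\beta$ when $\beta\le\beta_c$, and is strictly larger when $\beta>\beta_c$.
\end{corollary}

\begin{proof}
Write $C=\Cap(X[0,t])$. For $u,z,a,\eta>0$ and $n\ge1$,
\begin{equation}\label{5.5}
e^{-uaz}P[C\le az]\le S(t,u)\le\sum_{j=1}^ne^{-u(j-1)\eta z}P[C\le j\eta z]+e^{-un\eta z}.
\end{equation}
First take $z=t^{\frac{d-2}d}$, which is $o(m(t))$. By Theorem \ref{theo5.1}, $z^{-1}\log P[C\le az]$ tends to $-\lambda_d/(d\ell^2)$, where $a=\kappa_d\ell^{d-2}/d$. In (\ref{5.5}) we let $t\to\infty$, then $n\to\infty$, then $\eta\to0$. The limit in (\ref{5.3}) thus exists and equals
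\[
-\frac1d\,\inf_{\ell>0}\big\{u\,\kappa_d\ell^{d-2}+\lambda_d\ell^{-2}\big\}.
\]
The infimum is attained at $\ell^d=2\lambda_d/((d-2)u\kappa_d)$, which gives the stated value.

For (\ref{5.4}), we use (\ref{5.5}) with $z=m(t)$, $u=\beta s_t/m(t)$ and $\eta=1/(n+1)$, and apply Theorem \ref{theo4.1} and the continuity of $I$ on $(0,1]$. Finally, $\beta_c>0$ by (\ref{2.2}), because $\nu\le1$. The last assertion is a restatement of the definition of $\beta_c$.
\end{proof}

\begin{remark}\label{rem5.3}\rm ~

\smallskip\noindent
1) Let $\widetilde X$ be the discrete time walk formed by the jumps of $X$. For $\eta\in(0,1)$, outside an event of probability at most $2e^{-c\eta^2n}$,
\[
X[0,(1-\eta)n]\subset\widetilde X[0,n]\subset X[0,(1+\eta)n].
\]
All the speeds above are $o(t)$, the functions $m(t)$ and $s_t$ are regularly varying, and $I$ is continuous. Hence Theorems \ref{theo4.1} and \ref{theo5.1}, and with them Corollary \ref{cor5.2}, hold for $\widetilde X[0,n]$ with $n$ in place of $t$.

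\medskip\noindent
2) When $d=3$, the capacity of the range is not concentrated, see \cite{Cha}, so (\ref{1.5}) fails and our arguments do not apply. Small capacities in that dimension are studied in \cite{DO}, in connection with the law of the iterated logarithm.

\medskip\noindent
3) We have not treated deviations in which $b$ tends to $1$ with $t$. When $d\ge6$, it is natural to ask whether the exact constant for such deviations, beyond the Gaussian range, is given by the behaviour of $I(b)$ as $b\to1$, see (\ref{2.2}). One would also like to know whether the conditioned walk follows a minimizer of (\ref{0.4}), when one exists. \hfill$\square$
\end{remark}

\end{document}
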